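\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\NN}{\mathbb N}
\newcommand{\HH}{\mathbb H}
\newcommand{\DD}{\mathbb D}
\newcommand{\calH}{\mathcal H}
\newcommand{\calW}{\mathcal W}
\newcommand{\calR}{\mathcal R}
\newcommand{\calA}{\mathcal A}
\newcommand{\calE}{\mathcal E}
\newcommand{\calP}{\mathcal P}
\newcommand{\dd}{\mathfrak d}
\newcommand{\pa}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Ind}{Ind}
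\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\tr}{tr}
\newcommand{\step}[1]{\par\smallskip\noindent\underline{#1}\ }

\begin{document}

\title[The spectrum of self-similar NLS blowup in a half-plane]{Mode stability for self-similar blowup of slightly supercritical NLS: the complete spectrum in a half-plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\calH_b$, $0<b\ll1$, be the linearization of the slightly mass-supercritical NLS at the self-similar profile of Bahri, Martel and Rapha\"el. Z.~Li determined its unstable eigenvalues near the origin, and away from the origin for $d\le10$. He also predicted quantized stable eigenvalues near $\pm1+i\RR_+$. We determine all eigenvalues of $\calH_b$ in a half-plane $\Im z\le\delta$, with $\delta>0$ independent of $b$. The result holds in every dimension, with no restriction on the regularity or on the spherical class. Besides $2d+4$ eigenvalues near the origin, there are exactly two ladders of clusters near $\pm1+ib(\frac d2+n)$, and we compute their multiplicities. The proof combines Mehler's formula at complex times with energy estimates for a number of derivatives proportional to $b^{-1}$.
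\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Setting and background}
This paper concerns the equation
\begin{equation}\tag{NLS}
i\pa_tu+\Delta u+|u|^{p-1}u=0,\qquad x\in\RR^d,\qquad 0<s_c:=\frac d2-\frac2{p-1}\ll1 .
\end{equation}

\noindent\textit{Self-similar profiles.}
Stable blowup at the self-similar rate was found in this range by Merle, Rapha\"el and Szeftel \cite{MRS}. Bahri, Martel and Rapha\"el \cite{BMR} then constructed a small number $b=b(s_c,d)>0$ and a radial solution of
\begin{equation}\label{profile}
\Delta Q_b-Q_b+ib\Lambda Q_b+|Q_b|^{p-1}Q_b=0,\qquad \Lambda=\tfrac2{p-1}+x\cdot\nabla .
\end{equation}
It gives the blowup solution $(2b(T-t))^{-\frac1{p-1}-\frac i{2b}}Q_b\big(x/\sqrt{2b(T-t)}\big)$. As $s_c\to0$ we have $b\to0$, and $Q_b$ tends to the ground state $Q$ of $\Delta Q-Q+Q^{p_0}=0$, where $p_0=1+\frac4d$.

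Put $\Delta_b=\Delta+ib(\frac d2+x\cdot\nabla)$. The linearization at $Q_b$ in self-similar variables is
\begin{equation}\label{defH}
\calH_b=\begin{pmatrix}\Delta_b-1&0\\0&1-\Delta_{-b}\end{pmatrix}-ibs_c+\calW_b,\qquad
\calW_b=\begin{pmatrix}W_{1,b}&W_{2,b}\\-\overline{W_{2,b}}&-W_{1,b}\end{pmatrix},
\end{equation}
with $W_{1,b}=\frac{p+1}2|Q_b|^{p-1}$ and $W_{2,b}=\frac{p-1}2|Q_b|^{p-3}Q_b^2$. For $b=s_c=0$ this is the linearization $\calH_0$ at $Q$. An eigenvalue $z$ of $\calH_b$ describes a relative correction $(T-t)^{-iz/2b}$ to the blowup solution, so it is stable when $\Im z>0$. On $(\dot H^\sigma)^2$ the essential spectrum is the line $\Im z=b(\sigma-s_c)$, see \cite{Li0}, and the relevant eigenvalues are those below this line.

\medskip
\noindent\textit{Mode stability.}
Z.~Li \cite[Theorem 1.1]{Li1} proved for all $d\ge1$ that
\begin{equation}\label{LiThm}
\sigma_{\rm disc}\big(\calH_b|_{(\dot H^\sigma)^2}\big)\cap\{\Im z<b(\sigma-s_c),\ |z|\le\delta\}=\{0,-ib,-2ib\},
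\end{equation}
with multiplicities $1,d,1$, provided that $\delta$ is small and $\sigma-s_c>0$ is exponentially small in $1/b$. He also constructed two stable radial eigenvalues $i\lambda_{2,b}$ and $i\lambda_{3,b}$, where
\begin{equation}\label{lambda}
\lambda_{2,b}=2b(1+o(1)),\qquad \lambda_{3,b}\sim b^{-3}e^{-\pi/b}.
\end{equation}
Inside the disc $|z|\le\delta$ his uniqueness statement reaches heights $\Im z=O(b)$. Outside the disc, \cite[Theorem 1.2]{Li2} excludes eigenvalues with $\Im z<b^{d+5}$ when $d\le10$. That proof uses a numerically verified virial inequality. For $d=1$ there is also a formal and numerical study by Chapman et al.\ \cite{CKCKK}.

\medskip
\noindent\textit{The stable spectrum.}
Following an indication of Perelman \cite{Per}, Li predicted quantized eigenvalues near $\pm1+i\RR_+$, located near $\pm1+ib(\frac32+2n)$ for even functions on the line \cite[Comment 2]{Li1}. In \cite[Comment 3]{Li2} they are named as the obstacle to enlarging the range of $\sigma$.

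\subsection{Main result}
We use a notion of eigenvalue which does not refer to $\sigma$.

\begin{definition}
Let $\calA$ be the space of all $Z\in C^\infty(\RR^d;\CC^2)$ such that $\nabla^nZ\in L^2$ for all large $n$. A number $z\in\CC$ is a \emph{mode} if $\calH_bZ=zZ$ for some nonzero $Z\in\calA$. Its \emph{multiplicity} is the dimension of the span $\mathcal N(z)$ of the Jordan chains at $z$ which are contained in $\calA$.
\end{definition}

The modes are the eigenvalues which are uncovered as the regularity increases and the essential spectrum moves up (Lemma \ref{lemspace}). For small $h>0$ put
\[
\e(h)=h^{1/2}\ \ (d=1),\qquad \e(h)=|\log h|^{-1}\ \ (d=2),\qquad \e(h)=h^{\frac d2-1}\ \ (d\ge3).
\]

\begin{theorem}[All modes of $\calH_b$ in a half-plane]\label{main}
For every $d\ge1$ there are constants $\delta,C,s_c^*>0$, depending only on $d$, such that the following hold for $0<s_c<s_c^*$.
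\begin{enumerate}
\item \emph{Low-energy modes.} The modes in $\{|z|\le\delta\}$ are
\begin{equation}\label{six}
-2ib,\quad -ib,\quad 0,\quad i\lambda_{3,b},\quad ib,\quad i\lambda_{2,b},
\end{equation}
with multiplicities $1,d,1,1,d,1$.
\item \emph{Quantized modes.} Let $n\ge0$ be an integer with $bn\le\delta$. The discs
\[
D_n^\pm=\Big\{z:\ \big|z-\big(\pm1+ib(\tfrac d2+n)\big)\big|<C\,b\,\e\big(b(n+1)\big)\Big\}
\]
have radius less than $b/8$. If $d\ge2$, each of them contains exactly one mode in every spherical class $l\in\{n,n-2,n-4,\dots\}$ and none in the other classes. The total multiplicity is $\binom{n+d-1}{d-1}$. If $d=1$, each of them contains one even and one odd mode when $n$ is odd, and no mode when $n$ is even.
\item \emph{Completeness.} There is no other mode in $\{\Im z\le\delta\}$. The modes in {\rm(1)} and {\rm(2)} are algebraically simple within their spherical classes.
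\end{enumerate}
\end{theorem}

\begin{corollary}[The whole range of $\sigma$]\label{cor}
Let $d\ge1$, $0<s_c<s_c^*$ and $0\le\sigma<\frac d2$. The spectrum of $\calH_b$ on $(\dot H^\sigma)^2$ in $\{\Im z<b(\sigma-s_c)\}$ consists of the modes of Theorem \ref{main} in this half-plane, with the same multiplicities. For $\sigma\le\frac d2-C\e(b)$ only the modes \eqref{six} can occur. This part of the spectrum equals $\{0,-ib,-2ib\}$ if and only if $s_c<\sigma\le s_c+\lambda_{3,b}/b$.
\end{corollary}

\noindent\textit{Comments on Theorem \ref{main}.}

\medskip
\noindent\textit{1. Comparison with earlier results.}
The restrictions on $|z|$ and on $\sigma$ in \eqref{LiThm} are both removed. The known heights, $O(b)$ near the origin and $b^{d+5}$ elsewhere, are replaced by a constant. This corresponds to regularities up to $\delta/b$, and the half-plane contains about $\frac2{d!}(\delta/b)^d$ modes. In the disc $|z|\le\delta$, for fixed $s_c$, no further eigenvalue appears at any regularity.

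\medskip
\noindent\textit{2. Structure of the ladders.}
Part (2) proves the prediction of Li and Perelman and gives its form in every dimension. The numbers $ib(\frac d2+n)$ are the eigenvalues of $\Delta_b$ on polynomials. For $d\ge2$ the soliton moves them by a small fraction of their spacing. For $d=1$ it acts like a Dirichlet condition at the origin, so the even levels disappear and the odd ones are doubled.

\medskip
\noindent\textit{3. Difficulties and related methods.}
At height $\delta$ the eigenfunctions grow like $|x|^{\delta/b}$, while $\calW_b$ decays only like $|x|^{-2}$. Complex scaling does not apply directly, since the two components would have to be rotated in opposite directions. We use about $\delta/b$ derivatives instead. This loses a factor $e^{O(\sqrt\delta)/b}$, and the tail of $\calW_b$, which has size $e^{-c/b}$, compensates for the loss.

Mehler's formula and the Birman--Schwinger operator were used for $\calH_b$, with $b$ fixed, in \cite{Li0}. Defining modes by increasing the regularity is familiar from quasinormal modes \cite{War}, where large numbers of derivatives have also been used \cite{GW}. The comparison between $b>0$ and $b=0$ is close in spirit to the viscosity limits of \cite{Zw,Xi}.

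\medskip
\noindent\textit{4. Inputs and limits of the result.}
We take the pointwise bounds on $Q_b$ and the existence of the two eigenvalues \eqref{lambda} from \cite{BMR,Li1,Li2}. The mode stability theorems of \cite{Li1,Li2} are not used. We need that $\calH_0$ has no nonzero eigenvalue and no real resonance. For $d\le10$ this follows from \cite[Theorem 1.1]{Li2}, and T.~Kim \cite{Kim} excluded eigenvalues beyond the thresholds for all $d$. Appendix \ref{appA} supplies the remaining cases by an argument without numerics. The constant $\delta$ is not explicit, and we prove nothing about the rest of the region $\Im z>\delta$.

\subsection{Outline of proof}\mbox{}

\step{Step 0. Setup.}
In Section \ref{sec2} we realize the modes as the discrete spectrum of $\calH_b$ on a Sobolev space $X_k$ of high order. We then cut the potential at a radius of order $b^{-1}$, beyond the turning point $2/b$.

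\step{Step 1. Interior analysis.}
The kernel of $e^{it\Delta_b}$ is periodic, up to sign, in imaginary time. In Section \ref{sec3} we use this to continue the free resolvent up to a fixed height, between exponentially weighted spaces and uniformly in $b$. This solves the problem for the truncated potential in all spherical classes at once.

\step{Step 2. Exterior analysis.}
In Section \ref{sec4} we show that no eigenvalue enters the good region of Step 1 while the tail of the potential is switched on.

\step{Step 3. Counting.}
In Section \ref{sec5} we count the modes by the logarithmic residue theorem of Gohberg and Sigal.

\subsection{Notations}
Constants depend only on $d$ unless stated otherwise, and $b$ is always small. We use the same symbol for a space of scalar functions and for its $\CC^2$-valued version.
\begin{itemize}
\item $\NN=\{0,1,\dots\}$, $r=|x|$, $\la x\ra=(1+|x|^2)^{1/2}$, $s_+=\max(s,0)$ and $\nu=\frac{d-2}2$.
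\item $L^2_{\pm a}$ is the space with norm $\|e^{\pm a|x|}f\|_{L^2}$.
\item The spherical class $l$ consists of the functions $f(r)\mathcal Y_l$, where $\mathcal Y_l$ is a fixed spherical harmonic of degree $l$. For $d=1$ the classes $l=0,1$ are the even and the odd functions. All our operators commute with $O(d)$ and so preserve the classes.
\item $\HH=\calH_b+ibs_c=\HH^0+\calW_b$, where $\HH^0$ is the diagonal operator in \eqref{defH}.
\item $\calP_b=ib(\frac d2+\NN)$ and $R_b(\zeta)=(\Delta_b-\zeta)^{-1}$. If $\mathcal C$ denotes complex conjugation, then
\[
\calR_b(z):=(\HH^0-z)^{-1}=\diag\big(R_b(1+z),\,-\mathcal CR_b(1-\bar z)\mathcal C\big).
\]
\end{itemize}
The map $(Z^1,Z^2)\mapsto(\overline{Z^2},\overline{Z^1})$ anticommutes with $\HH^0$ and $\calW_b$. Hence all spectral statements are symmetric under $z\mapsto-\bar z$.

\part{Preparation}

\section{Preliminary spectral properties}\label{sec2}

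\subsection{Linearization around the ground state}
Let $\omega>0$. We call a smooth solution $Z=(Z^1(r),Z^2(r))\mathcal Y_l$ of $\calH_0Z=-\omega Z$ \emph{outgoing} if, for some $c_\infty\in\CC$ and $c>0$,
\begin{equation}\label{outgoing}
Z^1=c_\infty\mathfrak h(r)+O(e^{-cr}),\qquad Z^2=O(e^{-cr})\qquad(r\to\infty).
\end{equation}
Here $\mathfrak h=0$ for $\omega<1$, and $\mathfrak h=r^{-\nu}H^{(1)}_{\nu+l}(\sqrt{\omega-1}\,r)$ for $\omega>1$. For $\omega=1$ we take $\mathfrak h=r^{2-d-l}$ if $d\ge2$ and $\mathfrak h=1$ if $d=1$. By the equation, \eqref{outgoing} may be differentiated.

Variation of constants shows that a solution of the form $\calR_0(-\omega-i0)f$, with $f\in L^2_a$ and $a>0$, has outgoing spherical components. In the case $\omega=1$, $d\le2$, the same holds for every solution with $Z^1\in L^\infty$ and $Z^2\in L^2$.

\begin{proposition}[Spectrum of $\calH_0$]\label{propH0}
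Let $d\ge1$.
\begin{enumerate}
\item The spectrum of $\calH_0$ on $L^2$ is real, and $0$ is an isolated eigenvalue of algebraic multiplicity $2d+4$.
\item For every $\omega>0$, every outgoing solution is zero.
\end{enumerate}
\end{proposition}

Part (1) is classical \cite{Wei,Kwong,CGNT}. Part (2) is proved in Appendix \ref{appA}.

\subsection{Linearization around the self-similar profile}
The bounds in the next statement follow from \cite[Proposition 2.3]{Li2}, which collects results of \cite{BMR,Li1}. The last assertion is stated in \cite[Comment 2]{Li1} and proved in Sections 6 and 7 of that paper.

\begin{proposition}[\cite{BMR,Li1,Li2}]\label{propQb}
We have $s_c\sim b^{-1}e^{-\pi/b}$. The profile $Q_b$ is smooth, radial and nowhere zero, and $Q_b\to Q$ locally uniformly as $s_c\to0$. Moreover
\begin{gather}
|Q_b'|\lesssim|Q_b|\lesssim e^{-\frac12\min(r,2/b)}\qquad(r\ge0),\label{Qb1}\\
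|Q_b|\sim b^{-\frac12}e^{-\frac\pi{2b}}r^{-\frac2{p-1}},\qquad|\pa_r^nQ_b|\lesssim_n(br)^{-n}|Q_b|\qquad(r\ge4/b).\label{Qb2}
\end{gather}
There are numbers $\lambda_{2,b},\lambda_{3,b}$ as in \eqref{lambda} and smooth radial functions $Z_j\ne0$ such that $\calH_bZ_j=i\lambda_{j,b}Z_j$, $j=2,3$, and $|\pa_r^nZ_j|\lesssim_{b,n}r^{2-n}$ for $r\ge4/b$ and all $n$.
\end{proposition}

The symmetries of (NLS) give the eigenfunctions $(\phi,\bar\phi)$ with
\[
\phi=iQ_b+b\Lambda Q_b,\qquad \pa_jQ_b,\qquad iQ_b,\qquad(\pa_j+ibx_j)Q_b ,
\]
for the eigenvalues $-2ib$, $-ib$, $0$, $ib$; see \cite[Section 2.2]{Li1}. All these functions belong to $\calA$. So the six numbers \eqref{six} are distinct modes, and their multiplicities are at least $1,d,1,1,d,1$.

We also need bounds on $\calW_b$ which are uniform in the order of differentiation. They are proved in Appendix \ref{appB}.

\begin{lemma}[Estimates for the potential]\label{lempot}
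There are $c_0>0$, $L_0\ge4$ and $a\in(0,1)$ with $10aL_0\le c_0$ such that, with $r_b=L_0/b$,
\begin{align}
&|\calW_b|\lesssim e^{-3a|x|},\quad|\pa^\alpha\calW_b|\le C^{|\alpha|+1}\alpha!&&\text{for }|x|\le5r_b,\ \alpha\in\NN^d,\label{pot1}\\
&|\pa^\alpha\calW_b|\le e^{-c_0/b}\,\alpha!\,(C/|x|)^{|\alpha|}&&\text{for }|x|\ge r_b,\ |\alpha|\le b^{-1}.\label{pot2}
\end{align}
\end{lemma}

The operator $\Delta_b$ is conjugate to $\Delta+b^2|x|^2/4$ and is self-adjoint on $L^2$ with its maximal domain. Its group is (see \cite{Car,Li0})
\begin{equation}\label{group}
e^{it\Delta_b}f(x)=e^{-bdt/2}\big(e^{i\frac{1-e^{-2bt}}{2b}\Delta}f\big)(e^{-bt}x),
\end{equation}
and $R_b(\zeta)=-i\int_0^\infty e^{-it\zeta}e^{it\Delta_b}dt$ for $\Im\zeta<0$. For an integer $k\ge1$ and a number $\lambda\ge1$, let $X_k$ be the Banach space with norm
\[
\|u\|_{k,\lambda}=\max_{|\alpha|\le k+1}\lambda^{-|\alpha|}\big\|\la bx/\lambda\ra^{-(k-|\alpha|)_+}\pa^\alpha u\big\|_{L^2}.
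\]
The space does not depend on $\lambda$, and $C_c^\infty$ is dense in it. Operators on $X_k$ are given their maximal domains.

\begin{lemma}[Free resolvent on $X_k$]\label{lemfree}
On $X_k$ the resolvent $R_b(\zeta)$ is meromorphic in $\{\Im\zeta<bk\}$, with simple poles in $\calP_b$. The eigenspace at $ib(\frac d2+n)$ consists of polynomials, and passing to the leading part identifies it with the homogeneous polynomials of degree $n$. With $\ell_j=|\zeta-ib(\frac d2+j)|$,
\begin{equation}\label{freebound}
\|R_b(\zeta)\|_{k,\lambda}\le\Big(\frac1{bk-\Im\zeta}+\sum_{j<k}\frac1{\ell_j}\Big)\prod_{j<k}\Big(1+\frac{2d\lambda^2}{\ell_j}\Big).
\end{equation}
\end{lemma}

\begin{proof}
Let $(\Delta_b-\zeta)u=f$ with $u,f\in X_k$, and put $u_\alpha=\pa^\alpha u$. Differentiation gives $(\Delta_b+ib|\alpha|-\zeta)u_\alpha=\pa^\alpha f$. Hence
\begin{align}
u_\alpha&=R_b(\zeta-ib|\alpha|)\pa^\alpha f\quad\text{in }L^2,&&|\alpha|=k,k+1,\label{top}\\
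\big(\zeta-ib(\tfrac d2+|\alpha|)\big)u_\alpha&=\textstyle\sum_m(\pa_m+ibx_m)u_{\alpha+e_m}-\pa^\alpha f,&&|\alpha|<k.\label{rec}
\end{align}
Let $N_j$ be the maximum in $\|u\|_{k,\lambda}$ restricted to $|\alpha|\ge j$. By \eqref{top}, $N_k\le\|f\|_{k,\lambda}/(bk-\Im\zeta)$. By \eqref{rec} and $|bx|\le\lambda\la bx/\lambda\ra$, we have $N_j\le(1+2d\lambda^2/\ell_j)N_{j+1}+\|f\|_{k,\lambda}/\ell_j$ for $j<k$. This proves injectivity and the bound.

Given $f$, define $u_\alpha$ by \eqref{top} and then by \eqref{rec}. We claim that $\pa_qu_\alpha=u_{\alpha+e_q}$. For $|\alpha|=k$ this follows from $\pa_qe^{it\Delta_b}=e^{-bt}e^{it\Delta_b}\pa_q$. For $|\alpha|<k$ it follows by downward induction: differentiate \eqref{rec} and use the equation for $u_{\alpha+e_q}$. Thus $u_0\in X_k$ is a solution. It is meromorphic in $\zeta$ with simple poles.

If $f=0$ and $\zeta=ib(\frac d2+n)$, then \eqref{top} and \eqref{rec} give $\nabla^{n+1}u=0$. On polynomials $\Delta_b$ is triangular, with diagonal entry $ib(\frac d2+j)$ in degree $j$. Polynomials of degree $n$ lie in $X_k$ because $\frac d2+n<k$. This identifies the eigenspace.
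\end{proof}

\begin{lemma}[Independence of the space]\label{lemspace}
Let $Y=X_k$ and $\sigma=k$, or let $Y=\dot H^\sigma$ with $0\le\sigma<\frac d2$. The spectrum of $\calH_b$ on $Y$ in $\{\Im z<b(\sigma-s_c)\}$ is discrete, and the Riesz projection at $z$ has the finite-dimensional range $\mathcal N(z)$.
\end{lemma}

\begin{proof}
By \eqref{group}, $e^{it\Delta_b}$ has norm $e^{-b\sigma t}$ on $\dot H^\sigma$. So in both cases $\calR_b(z)$ is meromorphic on $Y$ for $\Im z<b\sigma$, with principal parts of finite rank, and $\calR_b(-iL)\to0$ as $L\to\infty$. By \eqref{Qb2}, $\calW_b$ is a symbol of order $-2$. Its dyadic decomposition therefore converges in the norm of multipliers on $Y$. Since $\calR_b$ gains two derivatives locally, $\calW_b\calR_b(z)$ is compact. By the analytic Fredholm theorem, $(\HH-z)^{-1}=\calR_b(I+\calW_b\calR_b)^{-1}$ is meromorphic with principal parts of finite rank.

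Let $F\in C_c^\infty$. For $z=-iL$ with $L$ large, the terms of the Neumann series for $(\HH-z)^{-1}F$ lie in $H^\infty$ and do not depend on $Y$. By analytic continuation the distribution $(\HH-z)^{-1}F$ does not depend on $Y$. The Riesz projections have finite rank and $C_c^\infty$ is dense, so their ranges do not depend on $Y$ either. The common range lies in $X_k$ for all large $k$, and hence in $\calA$. Conversely, the derivatives of an element of $\calA$ grow at most polynomially, so it lies in $X_k$ for all large $k$.
\end{proof}

\subsection{Logarithmic residues}
Let $D$ be a disc. Consider families $A(z)$ of bounded operators between Banach spaces which are meromorphic near $\overline D$, have principal parts of finite rank and Fredholm regular parts, and are holomorphic and invertible on $\pa D$. By \cite{GS} (see also \cite[Appendix C]{DZ}),
\[
\Ind_DA:=\frac1{2\pi i}\tr\oint_{\pa D}A(z)^{-1}A'(z)\,dz
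\]
is an integer and is additive under products. Moreover $\Ind_DA=\Ind_DB$ if $\|A^{-1}(A-B)\|<1$ on $\pa D$ (Rouch\'e's theorem). For a scalar function the index counts zeros minus poles. For $A(z)=H-z$ it is the total algebraic multiplicity $m_D(H)$ of the eigenvalues of $H$ in $D$. Finally,
\begin{equation}\label{swap}
\Ind_D(I+ST)=\Ind_D(I+TS),
\end{equation}
because both operators are Schur complements of $\big(\begin{smallmatrix}I&T\\-S&I\end{smallmatrix}\big)$.

\section{Interior analysis}\label{sec3}

\subsection{Scalar case}
In this subsection operators act from $L^2_a$ to $L^2_{-a}$. By \eqref{group}, the kernel of $e^{it\Delta_b}$ is $\phi_b(t)e^{ib|y|^2/2}e^{i\Psi}$, where
\[
\phi_b(t)=\Big(\frac b{4\pi i\sinh bt}\Big)^{d/2},\qquad\Psi=\frac{b\,\big(e^{-bt}(|x|^2+|y|^2)-2x\cdot y\big)}{4\sinh bt}.
\]
For $b=0$ we read $b/\sinh bt$ as $1/t$. Let $\kappa=1$ if $d\le2$ and $\kappa=0$ if $d\ge3$. Put
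\[
\gamma=\tfrac d2-1+\kappa>0,\qquad\rho=|x|+|y|,\qquad E_b(t;x,y)=\phi_b(t)e^{ib|y|^2/2}(e^{i\Psi}-\kappa).
\]
For $\Re t>0$ we have $|\Psi|\le b\rho^2/(4|\sinh bt|)\le\rho^2/(4\Re t)$. Hence
\begin{equation}\label{Eb}
|E_b|\lesssim\la\rho\ra^2\Big|\frac b{\sinh bt}\Big|^{1+\gamma}e^{\rho^2/(4\Re t)},
\end{equation}
and the exponential factor can be dropped when $t$ is real. Let $\Pi_bf$ be the constant function $\int e^{ib|y|^2/2}f(y)\,dy$. For $\Im\zeta<0$ we then have $R_b(\zeta)=g_b(\zeta)\Pi_b+G_b(\zeta)$ with
\[
g_b=-i\kappa\int_1^\infty e^{-it\zeta}\phi_b\,dt,\qquad G_b=-i\int_0^1e^{-it\zeta}e^{it\Delta_b}dt-i\int_1^\infty e^{-it\zeta}E_b\,dt .
\]
The family $G_0$ is the Fourier--Laplace transform of an integrable function with compact values. So it is compact and norm continuous on $\{\Im\zeta\le0\}$, and it tends to $0$ at infinity. We write
\[
h=\max(b,\Im\zeta),\quad\zeta^\flat=\zeta-i(\Im\zeta)_+,\quad\dd(\zeta)=\min\big(1,b^{-1}\dist(\zeta,\calP_b)\big),\quad h_0=a^2/16 .
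\]

\begin{lemma}[Continuation of the free resolvent]\label{lemG}
The families $g_b$ and $G_b$ extend meromorphically to $\{\Im\zeta<h_0\}$, and there
\begin{equation}\label{Gest}
|g_b(\zeta)|\lesssim\frac1{\dd(\zeta)(b+|\Re\zeta|)},\qquad\|G_b(\zeta)-G_0(\zeta^\flat)\|\lesssim\varpi(h)+\frac{h^\gamma}{\dd(\zeta)} .
\end{equation}
Here $\varpi$ is bounded and $\varpi(h)\to0$ as $h\to0$. The resulting continuation of $R_b$ agrees with that of Lemma \ref{lemfree} on compactly supported elements of $X_k$, and its principal parts have finite rank.
\end{lemma}

\begin{proof}
\step{1. A contour identity.}
Let $F$ be $\phi_b$ or $E_b(\cdot\,;x,y)$. It is holomorphic in $\Re t>0$, decays like $e^{-bd\Re t/2}$, and satisfies $F(t\mp2\pi i/b)=(-1)^dF(t)$. For $t_0>0$ and $\Im\zeta<bd/2$, Cauchy's theorem on a half-strip gives
\begin{equation}\label{contour}
(1-q)\int_{t_0}^\infty e^{-it\zeta}F\,dt=\int_{t_0}^{t_0\mp2\pi i/b}e^{-it\zeta}F\,dt,\qquad q=(-1)^de^{\mp2\pi\zeta/b}.
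\end{equation}
This continues the integral on the left to all $\zeta$. We choose the sign so that $\pm\Re\zeta\ge0$. On the segment $t=t_0\mp i\tau$ we then have $|e^{-it\zeta}|=e^{t_0\Im\zeta-\tau|\Re\zeta|}$. Also $|1-q|\gtrsim\dd(\zeta)$ if $\Im\zeta\ge b(\frac d2-\frac14)$ or $|\Re\zeta|\ge b$.

In these two cases the bound for $g_b$ follows from \eqref{contour} with $t_0=1$, since $|\phi_b|\lesssim1$ on $\Re t=1$. In the remaining case the defining integral is $O(b^{-1})$.

\step{2. Large times.}
For $F=E_b$ take $t_0=h^{-1}+\rho h^{-1/2}$. Then $t_0\Im\zeta+\rho^2/(4t_0)\le1+2\sqrt h\rho\le1+a\rho/2$. From $|\sinh(u+iv)|^2=\sinh^2u+\sin^2v$ we get
\[
\int_0^{2\pi/b}\Big|\frac b{\sinh b(t_0\mp i\tau)}\Big|^{1+\gamma}d\tau\lesssim\int_\RR\frac{d\tau}{(t_0^2+\tau^2)^{(1+\gamma)/2}}\lesssim h^\gamma .
\]
For $\Im\zeta\ge b(\frac d2-\frac14)$, \eqref{Eb} and \eqref{contour} therefore bound the continued integral over $(t_0,\infty)$ by $Ch^\gamma\dd^{-1}\la\rho\ra^2e^{a\rho/2}$. For smaller $\Im\zeta$ we have $h\lesssim b$ and $t_0\gtrsim b^{-1}$, and integration on the real axis gives the bound $Cb^\gamma\la\rho\ra^2$. In both cases the operator with this kernel has Hilbert--Schmidt norm $O(h^\gamma/\dd)$.

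\step{3. Small times.}
The rest of $G_b(\zeta)$ differs from $G_0(\zeta^\flat)$ by at most
\[
\int_0^1\|e^{it\Delta_b}-e^{it\Delta}\|\,dt+\int_1^\infty\big\|e^{-a\rho}\big(\mathbf 1_{t<t_0}e^{t(\Im\zeta)_+}E_b-E_0\big)\big\|_{L^2_{x,y}}dt .
\]
The first integrand is at most $2$, and for each $t>0$ it tends to $0$ with $b$ because the kernels converge. The function in the second norm is $O(t^{-1-\gamma}\la\rho\ra^2e^{-a\rho/2})$ and tends to $0$ pointwise as $h\to0$. Dominated convergence gives \eqref{Gest}.

The same decomposition with $h$ replaced by $h_0$ in $t_0$ shows that $G_b$ is meromorphic as an operator family. The agreement with Lemma \ref{lemfree} holds for $\Im\zeta<0$, hence everywhere. The statement on the rank follows by density.
\end{proof}

\begin{lemma}[The rank one term]\label{lemg}
Let $d\le2$. The function $g_0$ extends continuously to $\{\Im\zeta\le0\}\setminus\{0\}$; put $g_0(\infty)=0$. Consider a sequence of pairs $(b,\zeta)$ with $h\to0$, $\dd(\zeta)/\e(h)\to\infty$ and $\zeta\to\zeta_*\in\CC\cup\{\infty\}$.
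\begin{enumerate}
\item If $\zeta_*\ne0$, then $g_b(\zeta)\to g_0(\zeta_*)$.
\item If $\zeta_*=0$, then $|g_b(\zeta)|\to\infty$.
\end{enumerate}
Moreover, if $b(n+1)$ is small, the index of $g_b$ on the disc $|\zeta-ib(\frac d2+n)|<b/4$ is $0$ for $d=2$ and $(-1)^{n+1}$ for $d=1$.
\end{lemma}

\begin{proof}
When $\Re\zeta\ne0$, the contour defining $g_0$ can be turned to the half-line $1\mp i\RR_+$. This gives the extension. If $|\Re\zeta|\ge c>0$, then $q\to0$ in \eqref{contour}, and for $t_0=1$ the integrand is $O(e^{-\tau|\Re\zeta|})$. If $\Im\zeta\le-c$, the integrand on the real axis is $O(e^{t\Im\zeta})$. Part (1) follows by dominated convergence along subsequences.

Now let $|\zeta|\le1$ and $s=\frac d4+\frac{i\zeta}{2b}$, so that $\zeta=ib(\frac d2+n)$ corresponds to $s=-\frac n2$. The substitution $u=2bt$ gives
\[
g_b=-\frac i{2b}\Big(\frac b{2\pi i}\Big)^{d/2}\int_{2b}^\infty\frac{e^{-su}\,du}{(1-e^{-u})^{d/2}}\qquad(\Re s>0).
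\]
We use the beta integral for $d=1$ and Gauss's integral for $\Gamma'/\Gamma$ for $d=2$. The contribution of $(0,2b)$ is entire in $s$, and $b|s|\lesssim1$. With a constant $c\ne0$ we obtain
\[
g_b=c\,b^{-1/2}\frac{\Gamma(s)}{\Gamma(s+\frac12)}+O(1)\ \ (d=1),\qquad4\pi g_b=\log b+\frac{\Gamma'(s)}{\Gamma(s)}+O(1)\ \ (d=2).
\]
The formulas of Stirling and of reflection give $|\Gamma(s)/\Gamma(s+\frac12)|\gtrsim\dd\la s\ra^{-1/2}$ and $\Gamma'(s)/\Gamma(s)=\log\la s\ra+O(1/\dd)$. Since $b\la s\ra\sim b+|\zeta|$,
\[
1+|g_b|\gtrsim\dd\,(b+|\zeta|)^{-1/2}\ \ (d=1),\qquad4\pi g_b=\log(b+|\zeta|)+O(1/\dd)\ \ (d=2).
\]
Either $\dd=1$ or $b+|\zeta|\sim h$, and (2) follows in both cases.

On the boundary of the disc, $\dd=\frac14$. For $d=2$ we have $\Re g_b<0$ there, so the index is $0$. For $d=1$, Rouch\'e's theorem reduces the index to that of $\Gamma(s)/\Gamma(s+\frac12)$. At $s=-\frac n2$ this function has a simple pole for even $n$ and a simple zero for odd $n$.
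\end{proof}

\subsection{System case}
Let $\chi$ be any smooth radial function with values in $[0,1]$, equal to $1$ for $|x|\le4r_b$ and supported in $B=\{|x|<5r_b\}$. Put
\[
V=\chi\calW_b,\qquad K_b(z)=V\calR_b(z):L^2_a\to L^2_a,\qquad K_0(z)=\calW_0\calR_0(z).
\]
By \eqref{pot1} and the convergence of $Q_b$, we have $V\to\calW_0$ in $\mathcal L(L^2_{-a},L^2_a)$, uniformly in $\chi$. We write $h=\max(b,\Im z)$ and $\dd_*(z)=\min(\dd(1+z),\dd(1-\bar z))$. Let $\DD_n^\pm$ be the disc of radius $b/4$ about $\pm1+ib(\frac d2+n)$.

\begin{proposition}[The truncated problem]\label{propint}
For every sufficiently small $\delta_0>0$ there are $L\ge1$ and $\delta_1\in(0,\delta_0)$, with $L\e(\delta_1)\le\frac14$, such that the following hold for small $b$.
\begin{enumerate}
\item $\|(I+K_b(z))^{-1}\|\le L$ on the set
\[
\Sigma=\{|z|=\delta_0\}\cup\{|z|\ge\delta_0,\ \Im z\le\delta_1,\ \dd_*(z)\ge L\e(h)\}.
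\]
\item The index of $I+K_b$ on $\{|z|<\delta_0\}$ is $2d+4$.
\item If $\DD_n^\pm\subset\{\Im z\le\delta_1\}$, then $\pa\DD_n^\pm\subset\Sigma$. The index of $I+K_b$ on $\DD_n^\pm$ is $(-1)^{n+1}$ in the even class for $d=1$, and it is $0$ in every other spherical class.
\end{enumerate}
\end{proposition}

\begin{proof}
\step{1. Near the origin.}
By \eqref{Gest}, $K_b$ is holomorphic and uniformly bounded in $\{|z|<h_0\}$. By Lemmas \ref{lemG} and \ref{lemg} it converges to $K_0$ when $\Im z<0$. By Vitali's theorem it converges locally uniformly in the whole disc. For small $\delta_0$, Proposition \ref{propH0}(1) and the identity $\calH_0-z=(I+K_0(z))\calR_0(z)^{-1}$ show that $I+K_0$ is invertible on $|z|=\delta_0$ and has index $2d+4$. Here \eqref{swap} allows us to pass from $L^2$ to $L^2_a$. This gives (1) on the circle, and (2) by Rouch\'e's theorem.

\step{2. Limits away from the origin.}
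Suppose that (1) fails for all choices of the constants. Then there is a sequence of pairs $(b,z)$ with
\[
|z|\ge\delta_0,\qquad h\to0,\qquad\dd_*(z)/\e(h)\to\infty,
\]
along which $(I+K_b(z))^{-1}$ does not exist or has norm tending to infinity. We may assume that $\Re z\le0$ and $z\to z_*$, where $\Im z_*\le0$ or $z_*=\infty$. Since $h^\gamma\le\e(h)$, the error for $G_b$ in \eqref{Gest} tends to $0$.

If $z_*=\infty$, then $K_b(z)\to0$, a contradiction. If $z_*$ is finite, and $d\ge3$ or $z_*\ne-1$, then $K_b(z)$ tends to the compact operator $K_0(z_*-i0)$. Let $f$ be in the kernel of $I+K_0(z_*-i0)$. Then $Z=\calR_0(z_*-i0)f$ solves $\calH_0Z=z_*Z$. It lies in $L^2$ if $\Im z_*<0$, and its components are outgoing if $z_*$ is real. By Proposition \ref{propH0}, $f=0$. So the limit is invertible, again a contradiction.

\step{3. The threshold for $d\le2$.}
Let $z_*=-1$. Put $g=g_b(1+z)$, $\xi_b=V(1,0)^\top$ and $\eta_bf=\int e^{ib|y|^2/2}f^1dy$, and write $I+K_b=A_b+g\,\xi_b\eta_b$. On $L^2_a\oplus\CC$ we have
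\begin{equation}\label{border}
\mathbb A_b:=\begin{pmatrix}A_b&\xi_b\\\eta_b&-1/g\end{pmatrix}
=\begin{pmatrix}I&-g\xi_b\\0&1\end{pmatrix}\begin{pmatrix}I+K_b&0\\0&-1/g\end{pmatrix}\begin{pmatrix}I&0\\-g\eta_b&1\end{pmatrix}.
\end{equation}
By Lemmas \ref{lemG} and \ref{lemg},
\[
\mathbb A_b\to\mathbb A_0=\begin{pmatrix}A_0&\xi_0\\\eta_0&0\end{pmatrix},\qquad A_0=I+\calW_0\diag(G_0(0),-R_0(2)).
\]
The limit is a compact perturbation of the identity. Suppose that $\mathbb A_0(f,c)=0$. Then $\int f^1=0$, so $G_0(0)f^1=\lim_{\zeta\to0}R_0(\zeta)f^1$ is the Newton potential of $f^1$, and it is bounded. The function $Z=(G_0(0)f^1+c,\,-R_0(2)f^2)$ satisfies $f=-\calW_0Z$ and $\calH_0Z=-Z$. Its components are outgoing, so $Z=0$, $f=0$ and $c=0$. Hence $\mathbb A_0$ is invertible. By \eqref{border}, $(I+K_b)^{-1}$ is the upper left block of $\mathbb A_b^{-1}$, so it stays bounded. This contradiction proves (1). We may then decrease $\delta_1$ so that $L\e(\delta_1)\le\frac14$.

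\step{4. The index on the small discs.}
On $\pa\DD_n^-$ we have $\dd_*=\frac14$ and $|1+z|\lesssim h$. So the limits above, with $z_*=-1$, hold uniformly on these circles as $h\to0$. Decrease $\delta_1$ once more. For $d\ge3$, $I+K_b$ is then close to a fixed invertible operator on the circle, and its index is $0$ in every class. For $d\le2$ the same is true of $\mathbb A_b$, where the summand $\CC$ is attached to the class $l=0$. By \eqref{border}, the index of $I+K_b$ is that of $g$ for $l=0$, and it is $0$ for $l\ge1$. Lemma \ref{lemg} and the symmetry $z\mapsto-\bar z$ give (3).
\end{proof}

\section{Exterior analysis}\label{sec4}

Let $\delta_0$ be small. From now on we work in $X_k$ with
\[
k=\lceil2\delta_0/b\rceil,\qquad\lambda=\la z\ra^{1/2}.
\]
In particular $k+3\le b^{-1}\le r_b$. The letter $\calE$ denotes any quantity which is at most $\exp(C\sqrt{\delta_0}/b)$ when $b$ is small in terms of $\delta_0$, with $C$ depending only on $d$. Examples are $C^k$, $(C/\delta_0)^k$, $b^{-C}$ and $L$.

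For $m=1,2,4$ choose smooth radial functions $\chi_m$ with values in $[0,1]$, equal to $1$ for $|x|\le mr_b$ and supported in $\{|x|<(m+1)r_b\}$, such that
\begin{equation}\label{cutoff}
|\pa^\alpha\chi_m|\le C^{|\alpha|}\qquad(|\alpha|\le k+3).
\end{equation}
They are obtained by convolving the indicator function of $\{|x|\le(m+\frac12)r_b\}$ with $k+3$ mollifiers of radius $\frac13$. We apply Proposition \ref{propint} with $\chi=\chi_4$.

\subsection{Estimates with many derivatives}

\begin{lemma}\label{lemext}
For $z\in\Sigma$ and $m=1,2,4$ we have the operator bounds
\[
\|\calR_b(z)\|_{k,\lambda}\le\calE,\qquad\|(1-\chi_m)\calW_b\|_{k,\lambda}\le\calE e^{-c_0/b}.
\]
\end{lemma}

\begin{proof}
Let $\zeta$ be $1+z$ or $1-\bar z$. Then $\la\zeta\ra\sim\lambda^2$, $bk-\Im\zeta\ge\delta_0$ and $\dd(\zeta)\ge\e(b)\ge b^d$. If $|\zeta|\ge2$, then $\ell_j\gtrsim\lambda^2$ for $j<k$, and the product in \eqref{freebound} is at most $C^k$. If $|\zeta|\le2$, then $\lambda\lesssim1$ and $\ell_j\lesssim1$. In increasing order the numbers $\ell_j$ are at least $b^{d+1},\frac b2,\frac{2b}2,\dots,\frac{(k-1)b}2$. So the product is at most
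\[
\frac{C^k}{b^{d+k}(k-1)!}\le b^{-C}(C/\delta_0)^k .
\]
The first factor in \eqref{freebound} is at most $b^{-C}$. This proves the first bound.

By \eqref{pot2}, \eqref{cutoff} and $\alpha!\le b^{-|\alpha|}$,
\[
|\pa^\alpha((1-\chi_m)\calW_b)|\le e^{-c_0/b}C^{|\alpha|}\la bx\ra^{-|\alpha|}\qquad(|\alpha|\le k+1).
\]
Since $\lambda\ge1$ and $\la bx/\lambda\ra\le\la bx\ra$, the Leibniz rule gives the second bound.
\end{proof}

\subsection{Switching on the tail of the potential}
For $0\le\theta\le1$ put
\[
\calW^\theta=V+\theta(1-\chi_4)\calW_b,\qquad\HH_\theta=\HH^0+\calW^\theta .
\]

\begin{proposition}\label{propext}
Let $\delta_0$ be small in terms of $d$, and let $b$ be small in terms of $\delta_0$. Then $\Sigma$ lies in the resolvent set of $\HH_\theta$ on $X_k$ for all $\theta\in[0,1]$.
\end{proposition}

\begin{proof}
Let $z\in\Sigma$. The operator $\calW^\theta\calR_b(z)$ is compact on $X_k$, so it suffices to show that a solution $Z\in X_k$ of $\HH_\theta Z=zZ$ is zero. Define
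\[
\begin{array}{llll}
\psi=1-\chi_2,&F=[\HH^0,\psi]Z,&\Omega=\{2r_b\le|x|\le3r_b\}&\text{if }\lambda\le b^{-1},\\[2pt]
\psi=1,&F=-\chi_1\calW_bZ,&\Omega=\{|x|\le2r_b\}&\text{if }\lambda>b^{-1}.
\end{array}
\]
In both cases $F$ is supported in $\Omega$, and
\begin{equation}\label{psiZ}
(\HH^0-z)(\psi Z)=F-(1-\chi_1)\calW^\theta\psi Z .
\end{equation}

\step{1. Estimate of the source.}
Let $\Omega_j$ be the neighbourhood of $\Omega$ of width $r_b-j$. On $\Omega_0$ we have $\calW^\theta=\calW_b$, and the equation has the form $\Delta Z=M_1\cdot\nabla Z+\lambda^2M_2Z$. The coefficients satisfy
\[
|\pa^\beta M_1|+|\pa^\beta M_2|+|\pa^\beta\calW_b|\le C\beta!\,(Cb\lambda)^{|\beta|}\qquad\text{on }\Omega_0,\quad|\beta|\le k+1.
\]
This follows from \eqref{pot2} if $\lambda\le b^{-1}$, and from \eqref{pot1} if $\lambda>b^{-1}$. We claim that, for a large constant $C_1=C_1(d)$,
\begin{equation}\label{analytic}
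\|\pa^\alpha Z\|_{L^2(\Omega_{|\alpha|})}\le(C_1\lambda)^{|\alpha|}\|Z\|_{L^2(B)}\qquad(|\alpha|\le k+2).
\end{equation}
For $|\alpha|\le1$ this is Caccioppoli's inequality. Assume it up to order $j+1$, and let $|\alpha|=j\le k$. Since $\binom\alpha\beta\beta!\le b^{-|\beta|}$, the Leibniz rule gives
\[
\|\Delta\pa^\alpha Z\|_{L^2(\Omega_{j+1})}\le C\lambda(C_1\lambda)^{j+1}\sum_\beta(C/C_1)^{|\beta|}\,\|Z\|_{L^2(B)} .
\]
The sum is at most $2^d$ for large $C_1$. The interior estimate $\|\nabla^2u\|_{L^2(\Omega_{j+2})}\lesssim\|\Delta u\|_{L^2(\Omega_{j+1})}+\|u\|_{L^2(\Omega_{j+1})}$ then closes the induction.

By \eqref{analytic} and \eqref{cutoff}, $\|F\|_{k,\lambda}\le\calE\|Z\|_{L^2(B)}$. The derivative in the commutator costs a factor $\lambda$, but the commutator is used only when $\lambda\le b^{-1}$.

\step{2. The contribution of the tail.}
By \eqref{psiZ} and Lemma \ref{lemext},
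\[
\|\psi Z\|_{k,\lambda}\le\calE\|Z\|_{L^2(B)}+\calE e^{-c_0/b}\|\psi Z\|_{k,\lambda}.
\]
For small $\delta_0$ the last term is absorbed. Put $\tilde Z=\theta\calR_b(z)(1-\chi_4)\calW_bZ$. We have $\psi=1$ on the support of $1-\chi_4$, and $\la bx/\lambda\ra^k\le\calE$ on $B$. So Lemma \ref{lemext} gives
\[
\|\tilde Z\|_{L^2(B)}\le\calE e^{-c_0/b}\|Z\|_{L^2(B)} .
\]

\step{3. Conclusion.}
Put $f=VZ$. Then $Z=-\calR_b(z)f-\tilde Z$, and hence $(I+K_b(z))f=-V\tilde Z$. Proposition \ref{propint} gives $\|f\|_{L^2_a}\lesssim L\|\tilde Z\|_{L^2(B)}$. By \eqref{Gest}, $\calR_b(z):L^2_a\to L^2_{-a}$ has norm at most $b^{-C}$. Since $5ar_b\le c_0/(2b)$,
\[
\|Z\|_{L^2(B)}\le\calE e^{5ar_b}\|\tilde Z\|_{L^2(B)}\le\calE e^{-c_0/(2b)}\|Z\|_{L^2(B)} .
\]
For small $\delta_0$ this forces $Z=0$ on $B$. Step 2 then gives $\psi Z=0$, so $Z=0$.
\end{proof}

\part{Application}

\section{Existence and uniqueness of the modes}\label{sec5}

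We fix $\delta_0$ as in Proposition \ref{propext}, and then $L$ and $\delta_1$ as in Proposition \ref{propint}. All three depend only on $d$.

\subsection{The counting formula}

\begin{lemma}\label{lemcount}
Let $D$ be a disc with $\pa D\subset\Sigma$. Then, on $X_k$ and on each spherical class in $X_k$,
\[
m_D(\HH)=m_D(\HH^0)+\Ind_D(I+K_b).
\]
\end{lemma}

\begin{proof}
By Proposition \ref{propext}, the Riesz projection of $\HH_\theta$ for $D$ is norm continuous in $\theta$. Hence $m_D(\HH)=m_D(\HH^0+V)$. The identity $\HH^0+V-z=(I+V\calR_b(z))(\HH^0-z)$ now gives the formula, with the index of $I+V\calR_b$ computed on $X_k$.

It remains to pass to $L^2_a$. By elliptic regularity, $S=V\calR_b(z)$ is a meromorphic family of operators
\[
X_k\to H_0^{k+1}(B),\qquad H_0^j(B)\to H_0^{j+1}(B)\ \ (0\le j\le k),\qquad L^2_a\to L^2(B).
\]
It is compact on each of these spaces. Apply \eqref{swap}, with $T$ the inclusion in the opposite direction. This shows that the index of $I+S$ is the same on all of them.
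\end{proof}

\subsection{Proof of Theorem \ref{main}}
By Lemma \ref{lemspace}, a number $z$ with $\Im z\le\delta_0$ is an eigenvalue of $\HH$ on $X_k$ if and only if $z-ibs_c$ is a mode, and the multiplicities agree.

\step{1. Location.}
Let $z$ be such an eigenvalue with $\Im z\le\delta_1$. By Proposition \ref{propext}, $z\notin\Sigma$. So either $|z|<\delta_0$, or $\dd_*(z)<L\e(h)\le\frac14$. In the second case $z\in\DD_n^\pm$ for some $n$, and $h\sim b(n+1)$. Since $s_c\le\e(b)$, it follows that $z-ibs_c\in D_n^\pm$ if $C$ is a large multiple of $L$.

Fix $\delta\le\delta_1/2$ with $C\e(2\delta)<\frac18$. For $bn\le\delta$ we then have $D_n^\pm+ibs_c\subset\DD_n^\pm\subset\{\Im z\le\delta_1\}$. So the modes in $D_n^\pm$ correspond exactly to the eigenvalues of $\HH$ in $\DD_n^\pm$. Every mode in $\{\Im z\le\delta\}$ lies in one of these discs or corresponds to an eigenvalue with $|z|<\delta_0$.

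\step{2. Low-energy modes.}
The operator $\HH^0$ has no eigenvalue in $\{|z|<\delta_0\}$. By Lemma \ref{lemcount} and Proposition \ref{propint}(2), the total multiplicity of $\HH$ there is $2d+4$. The eigenfunctions listed in Section \ref{sec2} already account for this number. This proves (1) and shows that these modes have no Jordan blocks.

\step{3. Quantized modes.}
The homogeneous polynomials of degree $n$ are spanned by the functions $r^n\mathcal Y_l$ with $n-l\in2\NN$. By Lemma \ref{lemfree}, the multiplicity of $\HH^0$ in $\DD_n^\pm$ is therefore $1$ in these classes and $0$ in the others. By Lemma \ref{lemcount} and Proposition \ref{propint}(3), the same is true of $\HH$, except in the even class for $d=1$. There the multiplicity is $1-1=0$ for even $n$ and $0+1=1$ for odd $n$. This proves (2) and completes the proof of (3). \qed

\medskip
Corollary \ref{cor} follows from Theorem \ref{main} and Lemma \ref{lemspace}, because $bd/2\le\delta$ and all the discs $D_n^\pm$ lie above the line $\Im z=b(\frac d2-C\e(b))$.

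\appendix

\section{Properties of the ground state and of its linearization}\label{appA}

We prove Proposition \ref{propH0}(2). The notation of this appendix is local. The estimates for $Q$ use Emden--Fowler variables and Pohozaev-type functions, which are standard tools in the uniqueness theory of ground states. The comparison of $\calH_0$ with scalar operators goes back to Perelman \cite{Per}. Factorizations like \eqref{factor} appear in \cite{CGNT} for $d=1$ and, with another weight, in \cite{Kim}.

\subsection{Inequalities for the ground state}
Let $d\ge2$. A dot denotes the derivative in $t=\log r$. Put
\[
Y=-rQ'/Q>0,\quad X=Y-\nu,\quad P=r^2Q^{4/d},\quad K=\tfrac2{d+2}P,\quad J=\dot Y-K,\quad\mu=r^{d-2}Q^2 .
\]
The equation for $Q$ gives $\dot\mu=-2X\mu$ and
\begin{equation}\label{EF}
\dot X=X^2-\nu^2-r^2+P,\qquad\dot P=-\tfrac4d(X-1)P,\qquad\dot J=2XJ+2K-2r^2 .
\end{equation}
The functions $Y$, $\dot Y$ and $P$ are $O(r^2)$ at $0$ and at $\infty$. Their products with $\mu$ therefore vanish at both ends.

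\begin{lemma}\label{lemA1}
We have $J>K/(d+1)$. If $t_0$ is the point where $X=1$, there is $\kappa\in(0,1)$ such that
\begin{equation}\label{PT}
P\le\tfrac{d(d+1)}4\,\kappa^2\sech^2\big(\kappa(t-t_0)\big).
\end{equation}
\end{lemma}

\begin{proof}
Put $D=2Y-\dot Y$. By \eqref{EF},
\[
\tfrac d{dt}(\mu D)=2\mu Y\big(\tfrac2dP-Y\big),\qquad\tfrac d{dt}\log(Y/P)=\tfrac4dY-D/Y .
\]
Suppose that $D<0$ on a maximal interval. There $Y/P$ increases, so the derivative of $\mu D$ can change sign only from $+$ to $-$. But $\mu D$ is negative and tends to $0$ at both ends of the interval. This is impossible, so $\dot Y\le2Y$.

Next put $H=J-K/(d+1)$. By \eqref{EF},
\[
\tfrac d{dt}(\mu H)=2\mu r^2\Big(\frac{(d+2Y)Q^{4/d}}{d(d+1)}-1\Big).
\]
The logarithmic derivative of $(d+2Y)Q^{4/d}$ is $\frac{2\dot Y}{d+2Y}-\frac{4Y}d<0$. So $\mu H$, which vanishes at both ends, first increases and then decreases. Hence $H>0$, that is, $\dot X>\frac2{d+1}P$.

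Thus $X$ increases from $-\nu$ to $\infty$, and $P$ attains its maximum $P_0$ at $t_0$. The function $(X-1)^2+\frac d{d+1}P$ has derivative $2(X-1)(\dot X-\frac2{d+1}P)$. So it decreases strictly from $d^2/4$ to its minimum $\frac d{d+1}P_0$ at $t_0$. This gives $P_0=\frac{d(d+1)}4\kappa^2$ with $\kappa<1$, and
\[
|\dot P|=\tfrac4d|X-1|P\ge2\kappa P\sqrt{1-P/P_0}.
\]
Integration from $t_0$ in both directions gives \eqref{PT}.
\end{proof}

Let $c=\sqrt{3-4/d}\in[1,2)$, $\beta=X-2$ and $\gamma=\min(\beta,0)$. Define
\[
m=\dot\gamma-\gamma^2+\beta^2+c^2K+5J,\qquad n=\dot\gamma-\gamma^2+\beta^2+K+J .
\]

\begin{lemma}\label{lemA2}
The functions $m$ and $n$ are positive, and $mn>r^4$ wherever $X\ne2$.
\end{lemma}

\begin{proof}
Positivity is clear. By \eqref{PT}, $K<\frac{d(d+1)}{2(d+2)}$. With \eqref{EF} this gives
\begin{equation}\label{r2}
r^2=X^2-J+\tfrac d2K-\nu^2\le X^2-J+c_*K,\qquad c_*=\frac32+\frac{d-8}{2d(d+1)}<2 .
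\end{equation}
We have $c_*\le c$ unless $d=3$. Indeed $c_*=1,\frac75,\frac{29}{20}$ for $d=2,4,5$, and $c_*\le\frac32+\frac1{64}<c$ for $d\ge6$.

\step{1. An alternative.}
We claim that wherever $X\ge1$,
\begin{equation}\label{alt}
J\ge X-\tfrac12\qquad\text{or}\qquad r^2\le cK+(X-\tfrac12)J .
\end{equation}
Put $E=J-X+\frac12$ and $G=cK+(X-\frac12)J-r^2$. By \eqref{EF}, $\dot E=2G-(2c-1)K\le2G$ and
\[
\dot G=(2X+1)G+JE+K\Big[J-\big(2c-2+\tfrac{4c}d\big)(X-\tfrac12)-2c\big(1-\tfrac1d\big)\Big].
\]
Since $c^2(1+\frac2d)^2\ge(3-\frac4d)(1+\frac4d)\ge3$, we have $2c-2+\frac{4c}d\ge1$. So $\dot G\le(2X+1)G+(J+K)E$. If $E$ and $G$ are both negative at some $t\ge t_0$, they remain negative, and $\dot G\le3G$ from then on. This contradicts $G\ge-e^{2t}$.

\step{2. The region $X<2$.}
Here $n=2K+2J$ and $m=(1+c^2)K+6J>n$. So it suffices to show that $r^2\le2K+2J$. Let $1\le X\le2$. The second case of \eqref{alt} gives the bound directly. In the first case it follows from \eqref{r2} and $X^2\le3(X-\frac12)\le3J$.

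Let $t<t_0$. We may assume that $K<r^2$ at $t$. Since $K/r^2$ decreases, this holds on $[t,t_0]$. There
\[
\tfrac d{dt}(J/r^2)=2(X-1)J/r^2+2(K/r^2-1)<0 .
\]
So $(K+J)/r^2$ is larger at $t$ than at $t_0$, where it is at least $\frac12$.

\step{3. The region $X>2$.}
Here $\gamma=0$. Put $J_0=X-\frac12=\beta+\frac32$, $m_0=\beta^2+5J_0$, $n_0=\beta^2+J_0$ and $S=J_0^2+\frac14$. Expansion shows that $m_0n_0=S^2+5$.

Suppose that $J<J_0$. The quotient $(\beta^2+5J)(\beta^2+J)/J^2$ decreases in $J$, so it exceeds $m_0n_0/J_0^2>J_0^2$. By the Cauchy--Schwarz inequality and \eqref{alt}, $\sqrt{mn}>cK+J_0J\ge r^2$.

Suppose that $J\ge J_0$. Then $r^2\le S+c_*K$ by \eqref{r2}, and $mn\ge(m_0+c^2K)(n_0+K)>(S+cK)^2$. This settles the case $d\ne3$. For $d=3$ we have $c^2=\frac53$, $c_*=\frac{31}{24}$ and $K<\frac65$, so that
\[
(m_0+c^2K)(n_0+K)-(S+c_*K)^2=5+\tfrac K{12}\big((\beta-\tfrac{13}2)^2+\tfrac14\big)-\tfrac{K^2}{576}>0.\qedhere
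\]
\end{proof}

\subsection{Proof of Proposition \ref{propH0}(2)}\mbox{}

\step{1. Reductions.}
Let $\omega>1$. The radial system has a real symmetric potential. So the flux $r^{d-1}\Im(\overline Z\cdot\pa_rZ)$ is constant, and it vanishes at $r=0$. Hence $c_\infty=0$ in \eqref{outgoing}, and $Z\in L^2$. By \cite[Theorem 1.1]{Kim}, the linearization at an energy-subcritical ground state has no eigenvalue with $|\omega|>1$, in any dimension. So $Z=0$.

For $d=1$, $\calH_0$ has no nonzero eigenvalue and no bounded solution at the thresholds \cite{Per}, \cite[Theorem 1.1]{Li2}. It remains to treat $d\ge2$ and $0<\omega\le1$. We may assume that $Z$ is real. The radial factors $u=Z^1+Z^2$ and $w=Z^1-Z^2$ satisfy, in the class $l$,
\[
L_+u=\omega w,\qquad L_-w=\omega u,\qquad L_-=-\Delta+1-Q^{4/d},\qquad L_+=L_--\tfrac4dQ^{4/d}.
\]
We write $\tilde f=r^\nu f$, regarded as a function of $t$.

\step{2. The classes $l\ge1$.}
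The quadratic form of the system is
\[
\mathfrak q(u,w)=\mathfrak q_{p_0}(\tilde u)+\mathfrak q_1(\tilde w)+\int_\RR r^2(\tilde u^2-2\omega\tilde u\tilde w+\tilde w^2)\,dt,
\]
where $\mathfrak q_s(v)=\int_\RR\big(\dot v^2+((\nu+l)^2-sP)v^2\big)dt$. The last term of $\mathfrak q$ is nonnegative. By \eqref{outgoing} all the integrals converge for our solution, and $\mathfrak q(u,w)=0$.

The negative eigenvalues of the P\"oschl--Teller operator $-\pa_t^2-\ell(\ell+1)\kappa^2\sech^2(\kappa t)$ are simple and equal $-\kappa^2(\ell-j)^2$, where $j\in\NN$ and $j<\ell$. By \eqref{PT} we may compare $P$ with the case $\ell=\frac d2$, and $p_0P$ with the case $\ell=\frac d2+1$. Since $\kappa<1$, the form $\mathfrak q_1$ is positive definite for $l\ge1$, and so is $\mathfrak q_{p_0}$ for $l\ge2$. This settles the classes $l\ge2$.

For $l=1$ the comparison shows that $\mathfrak q$ is positive definite on a subspace of codimension one. Since $L_+Q'=0$ in this class, $\mathfrak q(-Q',\epsilon rQ)<0$ for small $\epsilon>0$. A nonzero solution is $\mathfrak q$-orthogonal to this pair, so $\mathfrak q$ would be nonpositive on a plane. This is impossible.

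\step{3. The radial class.}
Put $A=\pa_r+Y/r$ and $B=A-1/r$, and take adjoints in $L^2(r^{d-1}dr)$. With $\theta=\dot Y/r^2$ one has $L_-=A^*A$ and $AA^*=B^*B+2\theta$. We claim that
\begin{equation}\label{factor}
AL_+A^*=B^*MB,\qquad M:=N+4\theta-\tfrac4dQ^{4/d},\qquad N:=BB^*.
\end{equation}
The left side is $(B^*B+2\theta)^2-\frac4dAQ^{4/d}A^*$. Hence the difference of the two sides is a real symmetric operator of order at most one, and so a multiplication operator. Both sides annihilate $rQ$. Indeed $B(rQ)=0$, while $A^*(rQ)=-(dQ+2rQ')$, $L_+(dQ+2rQ')=-4Q$ and $AQ=0$. This proves \eqref{factor}.

We have $AL_+A^*(Aw)=\omega^2Aw$. Put $f_1=BAw$ and $f_2=\omega^{-1}Mf_1$. Then $B^*f_2=\omega Aw$ and $Nf_2=\omega f_1$. In the variable $t$,
\[
r^{\nu+2}Nr^{-\nu}=(\pa_t+\beta)(-\pa_t+\beta)=-\pa_t^2+\beta^2+K+J,
\]
and $r^2(M-N)=(2-\frac4d)K+4J$. The system therefore reads
\[
\pa_t^2\tilde f_1=(\beta^2+c^2K+5J)\tilde f_1-\omega r^2\tilde f_2,\qquad\pa_t^2\tilde f_2=(\beta^2+K+J)\tilde f_2-\omega r^2\tilde f_1 .
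\]
The function $f_1=Q(\pa_r^2-\frac1r\pa_r)(w/Q)$ is smooth, even and $O(r^2)$ at the origin. The same holds for $f_2$, since $M+\Delta-2d/r^2$ is a smooth even function. By \eqref{outgoing}, $\tilde f_1$ and $\tilde f_2$ are bounded as $t\to\infty$.

Let $\Phi=\sum_j\tilde f_j(\pa_t+\gamma)\tilde f_j$. Then $\Phi\to0$ as $t\to-\infty$, and by Lemma \ref{lemA2}
\[
\dot\Phi=\sum_j\big((\pa_t+\gamma)\tilde f_j\big)^2+m\tilde f_1^2+n\tilde f_2^2-2\omega r^2\tilde f_1\tilde f_2\ge0 .
\]
For large $t$, $2\Phi$ is the derivative of the bounded function $\tilde f_1^2+\tilde f_2^2$. Hence $\Phi\equiv0$, and Lemma \ref{lemA2} gives $f_1=f_2=0$. Then $Aw=0$, $\omega u=A^*Aw=0$ and $\omega w=L_+u=0$. \qed

\section{Derivative estimates for the self-similar profile}\label{appB}

We prove Lemma \ref{lempot}. Put $v=Q_b'/Q_b$ and $w=|Q_b|^{p-1}$. By \eqref{profile},
\begin{equation}\label{riccati}
v'+v^2+\Big(\frac{d-1}r+ibr\Big)v=1-\frac{2ib}{p-1}-w .
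\end{equation}
Let $W$ be $w$ or an entry of $\calW_b$. Then $|W|\sim w$, and $W'=(c_1v+c_2\bar v)W$ with bounded constants $c_1,c_2$.

\step{1. The exterior equation.}
For $r\ge4/b$ put $\tau=b^2r^2/2$, $y=brv$ and $\tilde y=y+i+\frac{2b}{p-1}$. Then
\begin{equation}\label{yeq}
(b\pa_\tau+i)\tilde y=G:=-w-\frac{y^2+(d-2)by}{2\tau},\qquad\pa_\tau\log W=\frac{c_1y+c_2\bar y}{2b\tau}.
\end{equation}
For fixed $b$, \eqref{Qb2} shows that $y$ and $w$ are symbols in $\tau$ of orders $0$ and $-1$. By \eqref{yeq}, $\tilde y$ is a symbol of order $-1$. Also $|W|\le e^{-2c_0/b}/\tau$, with $c_0=2/d$.

For $\vartheta\in(0,\frac12]$ and an integer $N\ge b^{-1}$ define
\[
[f](\tau)=\sum_{j=0}^N\frac{(\vartheta\tau)^j}{j!}|\pa_\tau^jf(\tau)|.
\]
Then $[fg]\le[f][g]$ and $[\tau^{-1}]\le2/\tau$. The function $[\tilde y]$ is continuous and tends to $0$ at infinity.

\step{2. A bootstrap from infinity.}
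Suppose that $[\tilde y]\le1$ on a half-line $[\tau_1,\infty)$ with $\tau_1\ge8$. There $[y]\le3$. If $\vartheta$ is small in terms of $d$, we get
\begin{equation}\label{Wjet}
[W]\le|W|\exp\big(\vartheta\tau[\pa_\tau\log W]\big)\le|W|e^{C\vartheta/b}\le e^{-c_0/b}/\tau .
\end{equation}
Hence $[G]\le C/\tau$. By \eqref{yeq},
\[
|\pa_\tau^j\tilde y|\le|\pa_\tau^jG|+b|\pa_\tau^{j+1}\tilde y|\quad(j<N),\qquad|\pa_\tau^N\tilde y(\tau)|\le\frac1b\int_\tau^\infty|\pa_\tau^NG| .
\]
Summing with the weights in $[\,\cdot\,]$ gives
\[
[\tilde y]\le[G]+\frac{bN}{\vartheta\tau}[\tilde y]+\frac1b\int_\tau^\infty\Big(\frac\tau s\Big)^N[G](s)\,ds\le\frac C\tau+\frac{bN}{\vartheta\tau}+\frac C{bN}.
\]
Take $N=\lceil C_2/b\rceil$ with $C_2$ large, and then $\tau_*$ large, both depending only on $d$. The right side is at most $\frac12$ for $\tau\ge\tau_*$. By continuity, $[\tilde y]\le1$ and \eqref{Wjet} hold on all of $[\tau_*,\infty)$.

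Put $L_0=\sqrt{2\tau_*}$ and fix $|x|\ge r_b$. Let $T$ be the Taylor polynomial of degree $N$ of $W$ at $\tau=b^2|x|^2/2$. For $\xi\in\CC^d$ with $|\xi|\le\vartheta|x|/3$, the number $\tau'=b^2(x+\xi)\cdot(x+\xi)/2$ satisfies $|\tau'-\tau|\le\vartheta\tau$. So $|T(\tau')|\le[W](\tau)$. The derivatives of $T(\tau')$ at $\xi=0$ agree with those of $W$ at $x$ up to order $N$. Cauchy's inequalities give \eqref{pot2}.

\step{3. The region $|x|\le5r_b$.}
The first bound in \eqref{pot1} follows from \eqref{Qb1} if $a$ is small in terms of $L_0$. We also choose $a$ so that $10aL_0\le c_0$.

The usual contraction argument for radial solutions with a given value at the origin can be run, for the pair $(Q_b,\overline{Q_b})$, among even holomorphic functions. It extends this pair to a fixed disc $|r|<r_0$, with values close to $Q(0)$. For $r_0/2\le r\le5r_b$, the triple $(v,\bar v,w)$ is bounded by \eqref{Qb1}. By \eqref{riccati} it solves a polynomial system whose coefficients are holomorphic and uniformly bounded near this interval. By Cauchy's existence theorem it extends boundedly to discs of a fixed radius, and so does $W$. Hence $\calW_b$ extends holomorphically, with a uniform bound, to a complex neighbourhood of fixed size of each point with $|x|\le5r_b$. Cauchy's inequalities give the second bound in \eqref{pot1}. \qed

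\end{document}
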